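\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}\newcommand{\vt}{\vartheta}\newcommand{\ls}{\lesssim}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}

\title{An It\^o theory for the generalised KPZ equation\\ with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct local strong solutions of the vector-valued generalised KPZ equation driven by space-time white noise, assuming only that the Christoffel symbols are of class $C^\alpha$ and that the noise coefficient is elliptic and of class $C^{1+\alpha}$, for some $\alpha>0$. The solution is the limit in probability of regularised It\^o equations, renormalised by a function of the unknown alone. It is Lipschitz in the initial condition in every $L^q(\Omega)$, and it satisfies an It\^o formula for functions of class $C^{2+\alpha}$. The proof uses no model and no diagrams. It follows the conditional expectation of the nonlinearity from one scale to the next.
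\end{abstract}
\tableofcontents

\section{Introduction}
We consider the generalised KPZ equation for a random field $u$ on $\R_+\times\T$, $\T=\R/\mathbb Z$, with values in $\R^d$:
\begin{equation}\label{gkpz}
\begin{cases}
\partial_tu=\partial_{xx}u+\Gamma(u)(\partial_xu)^{\otimes2}+\sigma(u)\xi\,,\\
u(0,\cdot)=v\,.
\end{cases}
\end{equation}
Here $\xi=\dot W$ is a space-time white noise with $d'$ components, $\sigma(a)$ is a $d\times d'$ matrix, and $\Gamma(a)$ is a linear map from symmetric $d\times d$ matrices to $\R^d$. When $\sigma\sigma^\top$ is an inverse Riemannian metric and $\Gamma$ collects its Christoffel symbols, \eqref{gkpz} describes a random string in a manifold \cite{Fun,BGHZ}. The solution is as rough in space as a Brownian path, so the quadratic term has no classical meaning.

For smooth coefficients the equation was solved by the theory of regularity structures \cite{Hai,BHZ,CH,BCCH}. Equations of this type have since been treated by renormalisation group and flow methods \cite{KM,CF} and by paracontrolled calculus \cite{BMo}; see \cite{SS} for recent work on global existence. These theories are pathwise, and they Taylor expand the coefficients. The usual fixed point argument for \eqref{gkpz} needs more than three derivatives of $\Gamma$ and more than four of $\sigma$.

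The same restriction affects the It\^o formula. Bellingeri \cite{Bel}, building on Zambotti \cite{Zam}, computed $(\partial_t-\partial_{xx})\varphi(u)$ when $\Gamma=0$ and $\sigma=1$. He needs $\varphi\in C^7_b$ for the pathwise formula and $\varphi\in C^4_b$ for its Skorohod form. He points out that regularity structures do not apply to irregular functions, and he leaves the case of \eqref{gkpz} open. For smooth data the chain rule was established in \cite{BGHZ}.

In finite dimensions there is a true gap between the two points of view. It\^o's theory needs one derivative of the coefficients, whereas the pathwise theory needs two \cite{Dav}. The stochastic sewing lemma \cite{Le} has produced a similar gain for elliptic equations driven by fractional Brownian motion \cite{MM}, and for heat equations with an irregular drift $b(u)$ \cite{ABLM,BM,DHL}. These are the results closest in spirit to ours, but they involve no divergent counterterm. If $d=1$, a change of variables formally removes $\Gamma$. For systems this fails as soon as the connection has curvature, and we know of no solution theory for \eqref{gkpz} below the pathwise regularity.

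In this article we give such a theory. We assume throughout that, for some $\alpha\in(0,1)$ and $\lambda>0$,
\begin{equation}\label{ass}
\Gamma\in C^\alpha_b\,,\qquad \sigma\in C_b^{1+\alpha}\,,\qquad \sigma\sigma^\top\ge\lambda\,\mathrm{Id}\,.
\end{equation}
In geometric terms, the metric is only $C^{1,\alpha}$. No relation between $\Gamma$ and $\sigma$ is required, and no invariant measure is used.

Let $\varrho$ be a smooth even probability density supported in $[-1,1]$, and set
\[
\varrho_\eps=\eps^{-1}\varrho(\cdot/\eps)\,,\qquad C_\eps=\tfrac12\|\varrho_\eps\|^2_{L^2}\,.
\]
Let $\Gamma_\eps$ be the convolution of $\Gamma$ with the centred Gaussian density of covariance $\eps\,\mathrm{Id}$. We study the It\^o equations
\begin{equation}\label{reg}
\begin{cases}
\partial_tu_\eps=\partial_{xx}u_\eps+\Gamma_\eps(u_\eps)(\varrho_\eps*\partial_xu_\eps)^{\otimes2}-c_\eps(u_\eps)+\sigma(u_\eps)\xi\,,\\
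u_\eps(0,\cdot)=v\,.
\end{cases}
\end{equation}
We write $\|\cdot\|_\beta$ and $[\,\cdot\,]_\beta$ for the norm and the seminorm of $C^\beta(\T;\R^d)$.

\begin{theorem}[Existence and stability]\label{main}
Assume \eqref{ass}. There exist $\beta\in(0,\frac12)$ and, for all small $\eps$, deterministic functions $c_\eps\in C^1_b(\R^d;\R^d)$ with
\[
\|c_\eps-C_\eps\,\Gamma\,\sigma\sigma^\top\|_\infty=O(\eps^{-1+\alpha/5})\,,
\]
such that the following holds. For every $v\in C^\beta$ there are a stopping time $T_*>0$ and an adapted continuous field $u$ on $[0,T_*)\times\T$ with these properties.
\begin{enumerate}
\item For every $T$, on the event $\{T<T_*\}$, $\sup_{t\le T}\|u_\eps(t)-u(t)\|_\beta\to0$ in probability. If $T_*<\infty$, then $[u(t)]_\beta$ is unbounded as $t\uparrow T_*$.
\item The limit $u$ is the same for all mollifiers $\varrho$.
\item Let $\tilde u$ be the limit started from $\tilde v$, and let $T_R$ be the first time at which $[u]_\beta$ or $[\tilde u]_\beta$ is at least $R$. For all $q,R,T<\infty$,
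\[
\E\sup_{t\le T\wedge T_R}\|u(t)-\tilde u(t)\|_\beta^q\le C_{q,R,T}\,\|v-\tilde v\|^q_\beta\,.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[It\^o formula]\label{ito}
Let $u$ be as in Theorem \ref{main}. Let $\varphi\colon\R^d\to\R$ have a bounded gradient and a Hessian in $C^\alpha_b$, and set $H=D\varphi\,\Gamma-D^2\varphi$. There are deterministic continuous functions $c^\varphi_\eps=C_\eps H\sigma\sigma^\top+o(\eps^{-1})$ such that for every smooth $\psi$ with compact support in $(0,T)\times\T$, on the event $\{T<T_*\}$,
\[
\big\langle(\partial_t-\partial_{xx})\varphi(u),\psi\big\rangle=\int_0^T\!\!\int_\T\psi\,(D\varphi\,\sigma)(u)\,dW+\lim_{\eps\to0}\big\langle H(u)(\varrho_\eps*\partial_xu)^{\otimes2}-c^\varphi_\eps(u),\psi\big\rangle\,,
\]
where the limit is in probability.
\end{theorem}

For linear $\varphi$, Theorem \ref{ito} says that $u$ itself solves \eqref{gkpz} with a renormalised square.

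\begin{remark}
The counterterm is produced by a recursion over scales, and only its leading part is explicit. The counterterms of the smooth theory are not available under \eqref{ass}. They contain $D^2\Gamma$, which is now a distribution, and products $\Gamma\,D\Gamma$, which are undefined for $\alpha\le\frac12$. If $\Gamma$ and $\sigma$ are constant, our recursion gives constants, as in the classical theory. As always, the limit depends on the finite part of the counterterm. We do not show that for smooth coefficients our choice belongs to the finite-dimensional family of \cite{BGHZ}; the two constructions may differ by a drift.
\end{remark}

Let us explain the mechanism. Let $b_t(v)$ be the expectation of the renormalised nonlinearity at time $t$, for the solution started from $v$. If we freeze the coefficients, the solution is Gaussian and $b_t(v)$ equals
\begin{equation}\label{heur}
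\Gamma(v)\Big[(\partial_xP_tv)^{\otimes2}-\tfrac12\|P_t\|^2_{L^2}\,\sigma\sigma^\top(v)\Big]\,,
\end{equation}
where $P_t$ is the periodic heat kernel. The function $\frac12\|P_t\|^2_{L^2}$ is the one which appears in the formula of \cite{Bel}. The quantity \eqref{heur} is of order $t^{-1/2}$.

Suppose that $b_t$ agrees with \eqref{heur} up to lower order at all small scales. The Bismut--Elworthy--Li formula \cite{EL} turns this bound into bounds on the derivative of $b_t$, without differentiating $\Gamma$. A martingale decomposition, in the spirit of \cite{Le}, then shows that the linearised nonlinearity is no worse than a multiplicative white noise.

It remains to keep $b_t$ close to \eqref{heur}. A local quantity at scale $t$, averaged over a longer time $T$, becomes a function of the value of $u$, up to a relative error $(t/T)^{1/2}$. This is a Gaussian form of the second order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}. The only obstruction is therefore a function of $u$, which we subtract. Tuning a relevant parameter scale by scale is Wilson's idea, applied to the pathwise equation in \cite{KM}. We apply it to the Markov semigroup, where the smoothing effect of the noise is available.

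Section \ref{s2} fixes the notation. In Section \ref{s3} we define the effective drifts and prove the a priori estimates. In Section \ref{s4} we choose the counterterm and prove Theorem \ref{main}. Section \ref{s5} contains the proof of Theorem \ref{ito}.

Some natural extensions are not treated here. Our argument uses the symmetry $x\mapsto-x$, so a term $h(u)\partial_xu$ would need more work. It also uses ellipticity in an essential way. Finally, the endpoint of bounded $\Gamma$ and Lipschitz $\sigma$, which is the exact counterpart of It\^o's hypothesis, is left open.

\section{H\"older spaces and stochastic calculus}\label{s2}
We set $\g=\alpha/1000$ and fix a small $\eta>0$. The notation $t^{a-}$ means $t^{a-c\eta}$, where the numerical constant $c$ may change from line to line but does not depend on $\eta$. Finitely many such constants occur, and we choose $\eta$ so that $c\eta\le\g/100$ for all of them. We put
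\[
\delta=\eta^2,\qquad \beta=\tfrac12-\delta,\qquad \beta'=\tfrac12-\tfrac\delta2,\qquad K=\eta^{-2},
\]
\[
t_n=t_0^{(1+\eta)^n},\qquad R_n=t_n^{-\delta},\qquad \rho_n=t_n^{1/2-\delta},\qquad q_n=t_n^{-\delta^2}.
\]
The constants in $\ls$ and $O(\cdot)$ depend on $\eta$ and on the data, but not on $n$, $\eps$ or $t_0$. The number $t_0$ is chosen last, so small that these constants are absorbed by the positive powers of $t_n$ that we gain.

Let $\cB_n=\{v\in C^\beta\colon[v]_\beta<R_n\}$, a convex set, and let $I_n(x)=[x-\rho_n,x+\rho_n]$. We use two local norms, both decreasing in $n$:
\[
|h|_{n,x}=\|h\|_{C^\beta(I_n(x))}+t_n^K\|h\|_\beta\,,\qquad
\|h\|_{n,x}=\sup_{I_n(x)}|h|+t_n^{1/4}|h|_{n,x}\,.
\]
For a function of space and time, $[\,\cdot\,]_{\beta'}$ is the H\"older seminorm for the parabolic distance $\|(t,x)\|=|t|^{1/2}+|x|$. The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, and $(\cF_t)$ is the filtration of the noise. We write $P*f$ for the space-time convolution, and $\Phi=P*\xi$.

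When we work \emph{at level $n$}, we abbreviate $t=t_n$ and $q=q_{n+1}$. A quantity is \emph{negligible} if it is $O(t^M)$ for every $M$. An event is \emph{overwhelming} if its complement has probability $O(2^{-q})$. We use two facts repeatedly.
\begin{itemize}
\item By Markov's inequality, $|Y|\le2\|Y\|_q$ on an overwhelming event.
\item Since $q/q_n=t^{-\eta\delta^2}$, H\"older's inequality shows that the part of $Y$ outside an overwhelming event has $L^{q_n}$ norm at most $\|Y\|_q$ times a negligible factor.
\end{itemize}

For a deterministic function $\psi$ on $[0,t]\times\T$, let
\[
\|\psi\|_*=\|\psi\|_{L^2_rL^2_x}+t^{-1/4}\|\psi\|_{L^2_rL^1_x}+\int_0^tr^{-3/4}\|\psi_r\|_{L^1}\,dr\,.
\]
A random distribution $f$ has \emph{size $A$} on an interval $I$ if $\|\langle f,\psi\rangle\|_q\ls A\|\psi\|_*$ for all $\psi$ supported in $[0,t]\times I$. If $\Sigma$ is adapted, then $\Sigma\xi$ has size $\sqrt q\,\sup\|\Sigma(r,y)\|_q$, by the Burkholder inequality. A function with $\|f(r,y)\|_q\le F(r)$ has size $\sup_rr^{3/4}F(r)$, and also size $t^{1/4}\|F\|_{L^2(0,t)}$.

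\begin{lemma}[Schauder estimate]\label{schauder}
Let $I^+$ be the $t^{1/2-\delta/2}$-neighbourhood of $I$. If $f$ has size $A$ on $I^+$ and size $A'$ on $\T$, then
\[
\big\|[P*f]_{\beta',[0,t]\times I}\big\|_q\ls t^{\delta/8}A+(\text{negligible})\,A'\,.
\]
The supremum of $|P*f|$ on $[0,t]\times I$ obeys the same bound with an extra factor $t^{\beta'/2}$.
\end{lemma}
\begin{proof}
Let $z,z'\in[0,t]\times I$ and $\psi=P(z-\cdot)-P(z'-\cdot)$. The usual heat kernel bounds give
\[
\|\psi\|_*\ls(\|z-z'\|\wedge\sqrt t)^{1/2}\le t^{\delta/8}\|z-z'\|^{1/2-\delta/4}.
\]
The part of $\psi$ outside $I^+$ satisfies this bound with an extra negligible factor. Kolmogorov's criterion, whose constant stays bounded for large $q$, gives the first claim. The second follows because $P*f$ vanishes at time $0$.
\end{proof}

\begin{lemma}\label{mart}
Let $p\ge2$.
\begin{enumerate}
\item If $M(r)$ is $\cF_r$-measurable and $\E[M(r)|\cF_{r-s}]=0$, then
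$\|\int M(r)dr\|_p^2\ls ps\int\|M(r)\|_p^2\,dr$.
\item Let $Y(x)$ be a functional of the noise, and let $\tilde Y(x)$ be its value after the noise outside $\R_+\times I_n(x)$ is resampled. If $\|Y(x)\|_p\le A$ and $\|Y(x)-\tilde Y(x)\|_p\le A'$ on the support of $\psi$, then
\[
\|\langle Y-\E Y,\psi\rangle\|_p\ls\sqrt{p\rho_n}\,A\,\|\psi\|_{L^2}+A'\|\psi\|_{L^1}\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, write the integral as $\int_0^s\sum_iM(r+is)\,dr$ and apply Burkholder's inequality to the sum. For the second, replace $Y(x)$ by its conditional expectation given the noise in $\R_+\times I_n(x)$, at a cost $A'$. The new field has range of dependence $2\rho_n$. Cut $\T$ into intervals of length about $2\rho_n$, group them into three independent families, and apply the same inequality.
\end{proof}

\section{Effective drifts}\label{s3}
\subsection{Construction}
Given $\eps$, let $N$ be the index with $t_{N+1}<\eps^2\le t_N$. A function $g\in C^2(\R^d;\R^d)$ is \emph{admissible} if
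\begin{equation}\label{adm}
\|D^jg\|_\infty\le t_N^{-1/2+100\g-j/4},\qquad j=0,1,2.
\end{equation}
By an \emph{equation} we mean \eqref{reg} with $c_\eps=C_\eps\Gamma_\eps\sigma\sigma^\top+g$ and $g$ admissible. We drop the index $\eps$ from its solution and write it as
\[
\partial_tu=\partial_{xx}u+b(u)+\sigma(u)\xi\,,\qquad
b(v)=\Gamma_\eps(v)\big[(\varrho_\eps*\partial_xv)^{\otimes2}-C_\eps\sigma\sigma^\top(v)\big]-g(v)\,.
\]
We only follow $u$ while it stays in $\cB_N$. We may therefore truncate the square smoothly where $|\varrho_\eps*\partial_xv|>\eps^{-2}$. The classical theory \cite{Wal,DPZ} then gives a global solution. It is differentiable in every $L^p(\Omega)$ with respect to the initial condition and to bounded adapted shifts of the noise. The constants of that theory depend on $\eps$, and we use them only to know that certain moments are finite.

For $a\in\R^d$, and with $\varrho_0$ the Dirac mass, define
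\[
\Lambda^{\eps,a}_s(v)=(\partial_xP_s\varrho_\eps*v)^{\otimes2}-\tfrac12\|P_s\varrho_\eps\|_{L^2}^2\,\sigma\sigma^\top(a)\,,\qquad
\ell^\eps_s(v)(x)=\Gamma(v(x))\,\Lambda_s^{\eps,v(x)}(v)(x)\,.
\]
Let $V_r=P_rv+\sigma(a)\Phi_r$ be the solution with frozen coefficients. Since $\partial_s\|P_s\varrho_\eps\|_{L^2}^2=-2\|\partial_xP_s\varrho_\eps\|^2_{L^2}$, we have
\begin{equation}\label{gauss}
\E\,\Lambda^{\eps,a}_s(V_r)=\Lambda^{\eps,a}_{s+r}(v)\,.
\end{equation}
Put $s_k=t_k$ for $k<N$, and $s_N=0$. For $v\in\cB_k$, heat kernel bounds and the evenness of $\varrho$ give
\begin{equation}\label{ellb}
|\partial_xP_{s_k}\varrho_\eps*v|\ls t_k^{-1/4-},\qquad
|\Lambda^{\eps,a}_{s_k}(v)|\ls t_k^{-1/2-},\qquad
|\Lambda^{\eps,a}_{t_k}(v)-\Lambda^{0,a}_{t_k}(v)|\ls\eps^2t_k^{-3/2-}.
\end{equation}

For $n<N$ let $\tau=\tau_n=t_n-s_{n+1}$. Start $u$ from $v$, and put $X_r=u_r-P_rv$. Let $S=S_n$ be the minimum of $t_n$ and the first time at which $[u_r]_\beta\ge2R_n$. Fix an even integer $p\ge12/\delta$ and a smooth function $\chi\colon\R_+\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
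\[
\chi_n=\chi(\cN)\,,\qquad \cN=\iint_{([0,\tau]\times\T)^2}\frac{|X(z)-X(z')|^p}{\|z-z'\|^{6+\beta p}}\,dz\,dz'\,.
\]
Since $X_0=0$, the Garsia--Rodemich--Rumsey inequality gives $\sup_{r\le\tau}[X_r]_\beta\ls\cN^{1/p}\ls[X]_{\beta'}$. So if $v\in\cB_n$ and $\cN\le2$, then $[u_r]_\beta\le R_n+O(1)$ on $[0,\tau]$. In particular $S\ge\tau$ and $u_\tau\in\cB_{n+1}$.

For a map $F$ from $\cB_{n+1}$ to bounded functions on $\T$, we write $\|F\|=\sup_{v,x}|F(v)(x)|$ and
\[
Q_nF(v)=\E\big[\chi_nF(u_\tau)\big]\,,\qquad v\in\cB_n\,.
\]
Clearly $\|Q_nF\|\le\|F\|$.

\begin{definition}
The \emph{effective drifts} are $b_N=b$ and $b_n=Q_nb_{n+1}$, where $b_n$ is defined on $\cB_n$. The equation is \emph{good at level $k$} if $\|b_k-\ell^\eps_{s_k}\|\le t_k^{-1/2+5\g}$. It is \emph{good beyond $n$} if it is good at all levels $k\in(n,N]$.
\end{definition}

At a good level, $\|b_k\|\ls t_k^{-1/2-}$. For $k<N$ and $v\in\cB_k$, introduce a centred increment and a cutoff error:
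\[
Z_k(v)=\chi_kb_{k+1}(u_{\tau_k})-b_k(v)\,,\qquad
\Theta_k(v)=\1_{S_k\ge\tau_k}(1-\chi_k)\,b_{k+1}(u_{\tau_k})\,.
\]
We write $D$ for the directional derivative in $v$. In $D\Theta_k$ the indicator is not differentiated.

\begin{proposition}[A priori estimates]\label{apriori}
Suppose that the equation is good beyond $n$. For $n\le k\le N$, $v,\tilde v\in\cB_k$ and $h\in C^\beta$,
\begin{align}
|Db_k(v)h(x)|&\le t_k^{-3/4-\g}\|h\|_{k,x}\,,\label{P1}\\
|Db_k(v)h(x)|&\le t_k^{-3/4+4\g}|h|_{k,x}\,,\label{P2}\\
|Db_k(v)h(x)-Db_k(\tilde v)h(x)|&\le t_k^{-1/2+2\g}|h|_{k,x}\qquad\text{if }\|v-\tilde v\|_{k,x}\le t_k^{6/11}.\label{P3}
\end{align}
If moreover $k<N$, then
\begin{align}
\|\langle Z_k(v),\psi\rangle\|_{q_k}&\le t_k^{-1/4-\g}\|\psi\|_{L^2}\,,\label{P4}\\
\|\langle DZ_k(v)h,\psi\rangle\|_{q_k}&\le\big(t_k^{-1/2+3\g}\|\psi\|_{L^2}+t_k^{-1/2+\g}\|\psi\|_{L^1}\big)\sup_{x\in\operatorname{supp}\psi}|h|_{k,x}\,,\label{P5}\\
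\|\Theta_k(v)(x)\|_{q_k}&\le t_k\,,\qquad\|D\Theta_k(v)h(x)\|_{q_k}\le t_k^K\|h\|_\beta\,.\label{P6}
\end{align}
\end{proposition}

The proof is a downward induction, and it occupies the rest of this section.

For $k=N$ we differentiate $b$. Its value at $x$ depends only on $v|_{I_N(x)}$. We have $\|D^j\Gamma_\eps\|_\infty\ls t_N^{(\alpha-j)/4-}$ for $j=1,2$, and
\[
|\varrho_\eps*\partial_xh(x)|\ls\min\big(t_N^{-1/2-}\|h\|_{N,x},\;t_N^{-1/4-}|h|_{N,x}\big).
\]
Together with \eqref{adm} and \eqref{ellb}, this gives \eqref{P1} and \eqref{P2}. It also bounds the left side of \eqref{P3} by a multiple of $(t_N^{-1+6/11-}+t_N^{-1/2+6\alpha/11-})|h|_{N,x}$, which suffices.

From now on we work at a level $n<N$. We assume that the equation is good beyond $n$ and that \eqref{P1}--\eqref{P6} hold for $k>n$.

\subsection{Estimates on the solution}
Let $n<j\le N$ and $0<r\le S$. Let $j(r)$ be the least $k\ge j$ with $s_k\le r$, and define the delayed drift $f_j(r)=b_{j(r)}(u_{r-s_{j(r)}})$. A telescoping sum gives
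\begin{equation}\label{tele}
b(u_r)=f_j(r)+\sum_{k=j}^{N-1}\1_{r\ge t_k}(Z_k+\Theta_k)(u_{r-t_k})\,,
\end{equation}
where $Z_k$ and $\Theta_k$ are computed with the noise shifted by $r-t_k$. Note that $t_{j(r)}\ge t_j\wedge r^{1+\eta}$. Hence $|f_j(r)|\ls(t_j\wedge r)^{-1/2-}$, and $|f_{n+1}(r)|\ls r^{-1/2-}$.

Below, all sources are multiplied by $\1_{r\le S}$, and all suprema and H\"older norms in time are taken over $[0,S]$.

\begin{lemma}\label{sol}
Let $[v]_\beta<2R_n$, $x\in\T$ and $a=v(x)$.
\begin{enumerate}
\item $b(u)-f_j$ has size $\sqrt q\,t_j^{1/4-\g}$.
\item $\|[X]_{\beta'}\|_q\ls t^{\delta/9}$. If $v\in\cB_n$, the event $\{S=t,\ \cN<1\}$ is overwhelming.
\item With suprema over $r\le S$ and $y\in I_n(x)$,
\[
\big\|\sup|u_r(y)-a|\big\|_q\ls t^{1/4-},\qquad\big\|\sup\|u_r-V_r\|_{n+1,y}\big\|_q\ls t^{1/2-2\g}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $r\ge t_k$ put $M(r)=\1_{r-t_k<S}\langle Z_k(u_{r-t_k}),\psi_r\rangle$. By the Markov property, $M(r)$ is centred given $\cF_{r-t_k}$. Since $q\le q_k$, Lemma \ref{mart} and \eqref{P4} give
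\[
\Big\|\int M(r)\,dr\Big\|_q\ls\sqrt q\,t_k^{1/4-\g}\|\psi\|_{L^2L^2}.
\]
Replacing $\1_{r-t_k<S}$ by $\1_{r\le S}$ changes the integrand on an interval of length at most $t_k$. The resulting error is at most $(t_k\int M^2)^{1/2}$, which obeys the same bound. Summing over $k$ and using \eqref{P6} proves the first claim.

It follows that $b(u)$ has size $t^{1/4-\g-}$, while $\sigma(u)\xi$ has size $\sqrt q$. Lemma \ref{schauder} gives the second claim. It also gives $|u_r(y)-a|\ls t^{1/4-}$ in $L^q$, uniformly for $|y-x|\le3\rho_n$. On that interval $(\sigma(u)-\sigma(a))\xi+b(u)$ has size $t^{1/4-\g-}$. Its convolution with $P$ is $u-V$, so Lemma \ref{schauder} gives the last bound.
\end{proof}

\begin{lemma}[Locality]\label{local}
Let $u,\tilde u$ start from $v,\tilde v\in\cB_n$ with $\|v-\tilde v\|_{n,x}\le t^{6/11}$. Suppose that they are driven by two white noises, for a common filtration, which coincide on $\R_+\times I_n(x)$. On an overwhelming event,
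\[
\|u_r-\tilde u_r\|_{n+1,y}\ls\|v-\tilde v\|_{n,x}+t^{5/9}\qquad\text{for all }r\le t,\ |y-x|\le\rho_n/2\,.
\]
\end{lemma}
\begin{proof}
Stop at $S\wedge\tilde S$. Comparing each solution with its Gaussian approximation gives $\|u_r-\tilde u_r\|_{n+1,y}\ls t^{1/2-2\g}$ in $L^q$ for $|y-x|\le3\rho_n/4$. We insert this bound in the equation.

Let $j\le N$ be the largest index with $t_j\ge t^{5/4}$. On the interval just considered, the difference of the noise terms has size $t^{1/2-2\g-}$. For $r\ge s_j$, \eqref{P1} shows that $f_j-\tilde f_j$ has size
\[
t^{3/4}\,t_j^{-3/4-\g}\,t^{1/2-2\g}\le t^{5/16-4\g}.
\]
If $j=N$ there is no other term. Otherwise $t_j\le t^{5/4-}$. Then $b(u)-f_j$, $f_j\1_{r<t_j}$ and their analogues for $\tilde u$ all have size $\sqrt q\,t_j^{1/4-\g}\le t^{5/16-4\g}$. Lemma \ref{schauder} concludes, because $\frac9{16}-5\g>\frac59$.
\end{proof}

\subsection{The linearised equation}
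Let $w$ be the derivative of $u$ with respect to $v$ in the direction $h$. It solves
\[
\partial_tw=\partial_{xx}w+Db(u)w+(D\sigma(u)w)\,\xi\,,\qquad w_0=h\,.
\]

\begin{lemma}\label{lin}
Let $[v]_\beta<2R_n$ and $a=v(x)$.
\begin{enumerate}
\item $\big\|\sup_r\|w_r\|_\beta+[w-Ph]_{\beta'}\big\|_q\ls\|h\|_\beta$.
\item If $\hat I$ is the $\rho_n/10$-neighbourhood of an interval $I$, then
\[
\big\|\sup_r\|w_r\|_{C^\beta(I)}\big\|_q\ls\|h\|_{C^\beta(\hat I)}+t_{n+1}^K\|h\|_\beta\,.
\]
\item With suprema over $r\le S$ and $|y-x|\le\rho_n/2$,
\begin{align*}
\big\|\sup|w_r(y)-h(x)|\big\|_q&\ls t^{1/4-}|h|_{n,x}\,,\\
\big\|\sup\|w_r-P_rh-(D\sigma(a)h(x))\Phi_r\|_{n+1,y}\big\|_q&\ls t^{1/4+3\g-}|h|_{n,x}\,.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L(I)$ be the left side in the second claim. It is finite. Use \eqref{tele} with $j=n+1$, every term being replaced by its derivative in the direction $w$.

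By \eqref{P2}, the delayed term at $y$ is at most $t^{3\g}r^{-3/4}\sup_s|w_s|_{n+1,y}$. The terms $DZ_k(u_{r-t_k})w_{r-t_k}$ are centred given $\cF_{r-t_k}$. We treat them as in Lemma \ref{sol}, with \eqref{P5} in place of \eqref{P4}. The terms $D\Theta_k$ are bounded by \eqref{P6}. Altogether, on any interval $I$,
\begin{equation}\label{sizeDb}
Db(u)w\quad\text{has size}\quad\sqrt q\,t^{3\g}\big(L(I^+)+t_{n+1}^KL(\T)\big).
\end{equation}
The noise term has size $\sqrt q\,L(I)$. Lemma \ref{schauder} therefore gives
\[
L(I)\ls\|h\|_{C^\beta(I^+)}+t^{\delta/9}L(I^{++})+t_{n+1}^K\big(L(\T)+\|h\|_\beta\big).
\]
For $I=\T$ we absorb $L(\T)$ on the left and obtain the first claim. For general $I$ we iterate the inequality $\lceil18K/\delta\rceil$ times. The total enlargement of $I$ is less than $\rho_n/10$, so the second claim follows.

By the second claim, on $\{|y-x|\le4\rho_n/5\}$ the noise term has size $\sqrt q\,|h|_{n,x}$ and $Db(u)w$ has size $t^{3\g-}|h|_{n,x}$. This gives the first bound of the third claim, even for $|y-x|\le3\rho_n/4$. On that interval $(D\sigma(u)w-D\sigma(a)h(x))\xi$ has size $t^{\alpha/4-}|h|_{n,x}$, by Lemma \ref{sol}. One more application of Lemma \ref{schauder} gives the last bound.
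\end{proof}

An \emph{observable of level $k$} is a map $F$ from $\cB_k$ to bounded functions on $\T$ with two properties. It commutes with translations and with $x\mapsto-x$. It is Gateaux differentiable, with $|DF(v)h(x)|\le t_k^{-1/\g}|h|_{k,x}$. By \eqref{P2}, $b_{n+1}$ is an observable. We write $\sigma^\dagger=\sigma^\top(\sigma\sigma^\top)^{-1}$.

\begin{lemma}[Local Bismut--Elworthy--Li formula]\label{bel}
Let $F$ be an observable of level $n+1$ with $\|F\|\le t^{-1}$. Let $\zeta$ be a smooth bump at scale $\rho_n$, equal to $1$ on $\{|y-x|\le\rho_n/4\}$ and supported in $\{|y-x|\le\rho_n/2\}$. For $v\in\cB_n$,
\begin{equation}\label{belf}
DQ_nF(v)h(x)=\E\big[\chi_nF(u_\tau)(x)\,M\big]+O(t^{K+1}\|h\|_\beta)\,,\qquad
M=\frac1\tau\int_0^{\tau\wedge S}\!\!\int_\T\zeta\,\sigma^\dagger(u)w\cdot dW\,.
\end{equation}
Moreover $\|M\|_2\ls t^{-1/4-}\|h\|_{n,x}$. Hence $Q_nF$ is an observable of level $n$, and
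\begin{equation}\label{smooth}
|DQ_nF(v)h(x)|\ls t^{-1/4-}\|F\|\,\|h\|_{n,x}+t^{K+1}\|h\|_\beta\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $J_{r,s}$ be the flow of the linearised equation. Shift the noise in the adapted direction $\tau^{-1}\1_{r\le\tau\wedge S}\,\zeta\sigma^\dagger(u)w$. For $s\le\tau\wedge S$, the corresponding derivative of $u_s$ is
\[
\hat w_s=\frac1\tau\int_0^sJ_{r,s}(\zeta w_r)\,dr\,.
\]
By Gaussian integration by parts, $\E[\chi_nF(u_\tau)M]$ is the mean of the derivative of $\chi_nF(u_\tau)$ along $\hat w$. On the other hand, $DQ_nF(v)h$ is the mean of its derivative along $w$.

In both expressions the derivative of $\chi_n$ vanishes on $\{\cN<1\}$. By Lemma \ref{lin} it is $O(t^{-2}\|h\|_\beta)$ in $L^q$. Its contribution is therefore a negligible multiple of $\|h\|_\beta$.

It remains to bound $\E[\chi_nDF(u_\tau)(w_\tau-\hat w_\tau)(x)]$. On $\{S\ge\tau\}$,
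\[
w_\tau-\hat w_\tau=\frac1\tau\int_0^\tau J_{r,\tau}\big((1-\zeta)w_r\big)\,dr\,.
\]
Apply the second claim of Lemma \ref{lin} from time $r$, with $I=I_{n+1}(x)$. Since $1-\zeta$ vanishes on $\hat I$, we get $|w_\tau-\hat w_\tau|_{n+1,x}\ls t_{n+1}^Kt^{-1}\|h\|_\beta$ in $L^q$. As $t_{n+1}^K=t^{K+1/\eta}$, this proves \eqref{belf}.

On the support of $\zeta$, Lemma \ref{lin} gives $\|w_r(y)\1_{r\le S}\|_2\ls t^{0-}\|h\|_{n,x}$. The bound on $M$ follows from the It\^o isometry, because $(\rho_n/\tau)^{1/2}\ls t^{-1/4-}$.
\end{proof}

\subsection{Closing the induction}
\begin{proof}[Proof of Proposition \ref{apriori}]
We prove \eqref{P1}--\eqref{P6} for $k=n$. Put $Y=\chi_nb_{n+1}(u_\tau)$, so that $|Y|\ls t^{-1/2-}$. The bound \eqref{P1} follows from \eqref{smooth}. The bounds \eqref{P6} follow from Lemmas \ref{sol} and \ref{lin}, since $\Theta_n$ and $D\Theta_n$ vanish on an overwhelming event.

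\emph{Proof of \eqref{P2}.} In \eqref{belf} we replace $Y(x)$ and $M$ by
\[
Y^0=\Gamma(a)\Lambda^{\eps,a}_{s_{n+1}}(V_\tau)(x)\,,\qquad M^0=\frac1\tau\int_0^\tau\!\!\int_\T\zeta\,\sigma^\dagger(a)h(x)\cdot dW\,.
\]
Goodness at level $n+1$, Lemma \ref{sol} and \eqref{ellb} give $\|Y(x)-Y^0\|_2\ls t^{-1/2+5\g-}$. Lemmas \ref{sol} and \ref{lin} give $\|M-M^0\|_2\ls t^{0-}|h|_{n,x}$. The replacement therefore costs $t^{-3/4+5\g-}|h|_{n,x}$.

By Gaussian integration by parts, $\E[Y^0M^0]$ is the mean derivative of $Y^0$ when $V_\tau$ moves in the direction $h(x)\,\tau^{-1}\int_0^\tau P_r\zeta\,dr$. Now $Y^0$ depends only on the mollified gradient of $V_\tau$ at $x$, and $\zeta$ is constant near $x$. So this derivative is a negligible multiple of $|h(x)|$.

\emph{Proof of \eqref{P3}.} Drive the solutions from $v$ and $\tilde v$ by the same noise. Lemma \ref{local} and \eqref{P1} give $\|Y(x)-\tilde Y(x)\|_2\ls t^{-3/4+6/11-\g-}$. On the support of $\zeta$ we have $|u-\tilde u|\ls t^{6/11}$ on an overwhelming event. By the third claim of Lemma \ref{lin}, $w-\tilde w$ is $O(t^{1/4+3\g-}|h|_{n,x})$ there in $L^2$. Hence $\|M-\tilde M\|_2\ls t^{3\g-}|h|_{n,x}$. By \eqref{belf}, the left side of \eqref{P3} is at most a multiple of
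\[
\big(t^{-1/2+1/22-\g-}+t^{-1/2+3\g-}\big)|h|_{n,x}\,.
\]

\emph{Proof of \eqref{P4} and \eqref{P5}.} Now let a tilde denote resampling of the noise outside $I_n(x)$, with the same initial condition. By Lemmas \ref{sol}--\ref{lin}, on an overwhelming event we have $\cN<1$, $\tilde\cN<1$ and
\[
\|u_\tau-\tilde u_\tau\|_{n+1,x}\le t_{n+1}^{6/11},\qquad|w_\tau|_{n+1,x}\ls|h|_{n,x},\qquad\|w_\tau-\tilde w_\tau\|_{n+1,x}\ls t^{1/4+3\g-}|h|_{n,x}.
\]
On this event \eqref{P1} gives $|Y(x)-\tilde Y(x)|\le t^{-1/4}$. So \eqref{P4} follows from Lemma \ref{mart}, with $A=t^{-1/2-}$ and $A'=O(t^{-1/4})$.

On the same event $DYh=Db_{n+1}(u_\tau)w_\tau$. By \eqref{P2}, its value at $x$ is $O(t^{-3/4+4\g-}|h|_{n,x})$. Moreover
\[
DYh-D\tilde Yh=\big(Db_{n+1}(u_\tau)-Db_{n+1}(\tilde u_\tau)\big)w_\tau+Db_{n+1}(\tilde u_\tau)(w_\tau-\tilde w_\tau)\,.
\]
By \eqref{P3} and \eqref{P1}, this is $O(t^{-1/2+2\g-}|h|_{n,x})$ at $x$. Lemma \ref{mart} now gives \eqref{P5}.

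In each of the six bounds a positive power of $t$ is left over, and it absorbs the implicit constant. This closes the induction.
\end{proof}

In particular, Lemmas \ref{sol}--\ref{bel} hold at level $n$ whenever the equation is good beyond $n$.

\section{Renormalisation functions}\label{s4}
\subsection{Comparison of two equations}
Let $A$ and $B$ be two equations, with finest levels $N_A$ and $N_B$. Fix a level $m$ of one of two kinds:
\begin{itemize}
\item $m<N_A\wedge N_B$, in which case we put $\kappa=t_m^{1/7}$;
\item $m=N_A=N_B$, in which case we put $\kappa=0$.
\end{itemize}
Define
\[
\Delta_k=b^B_k-b^A_k\quad(k\le m)\,,\qquad E_n=\kappa+\sum_{k=n+1}^mt_{k-1}^{1/2}\|\Delta_k\|\quad(n<m)\,.
\]

\begin{lemma}\label{comp}
Let $n<m$, and suppose that both equations are good beyond $n$. Let $u^A,u^B$ start in $\cB_n$ and be driven by the same noise. Put $w=u^A-u^B$ and $S=S^A\wedge S^B$.
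\begin{enumerate}
\item $\big\|\sup_{r\le S}\|w_r\|_\beta+[w-Pw_0]_{\beta'}\big\|_q\ls\|w_0\|_\beta+t^{1/12}E_n$.
\item $\|\1_{S\ge\tau}(\Theta^A_n-\Theta^B_n)(x)\|_{q_n}\le t\,(\|w_0\|_\beta+E_n)$.
\item If $w_0=0$, then $\|\chi^A_nb^B_{n+1}(u^A_\tau)(x)-\chi_n^Bb^B_{n+1}(u^B_\tau)(x)\|_{q_n}\le t^{-3/7}E_n$. Consequently
\begin{equation}\label{rec}
\|\Delta_n-Q^A_n\Delta_{n+1}\|\le t_n^{-3/7}E_n\,.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by downward induction on $n$. Let $L=\|\sup_{r\le S}\|w_r\|_\beta\|_q$. We subtract the decompositions \eqref{tele} of the two equations, with $j=n+1$, and bound the sizes of the resulting terms.

If $\kappa\ne0$, we bound the terms with $k\ge m$, and the delayed drift for $r<t_m$, separately for each equation. By Lemma \ref{sol} they have size $\sqrt q\,t_m^{1/4-\g}\le\sqrt q\,t^{1/10}\kappa$. If $\kappa=0$ there are no such terms.

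For $r\ge s_m$ the index $j(r)$ is the same for both equations. The delayed drifts differ by $\Delta_{j(r)}$ plus a term controlled by \eqref{P2}. Since $j(r)=k$ implies $r\le t_{k-1}$, their difference has size $t^{1/4}E_n+L$.

For $n<k<m$ put $v=u^A_{r-t_k}$ and $\tilde v=u^B_{r-t_k}$, and write
\[
Z^A_k(v)-Z^B_k(\tilde v)=\big(Z_k^A(v)-Z_k^A(\tilde v)\big)+\big(Z^A_k(\tilde v)-Z^B_k(\tilde v)\big).
\]
Both brackets are centred given $\cF_{r-t_k}$. We bound the first by integrating \eqref{P5} along the segment from $\tilde v$ to $v$. By the third claim at level $k$, the second is at most $2\|\Delta_{k+1}\|+2t_k^{-3/7}E_k$ in $L^{q_k}$, at each point. As in Lemma \ref{sol}, the sum over $k$ has size $\sqrt q\,(L+t^{1/4}E_n)$. The cutoff errors obey the same bound, by the second claim at level $k$.

The noise term has size $\sqrt q\,L$. Lemma \ref{schauder} now gives $\|[w-Pw_0]_{\beta'}\|_q\ls t^{\delta/9}(L+t^{1/10}E_n)$, and the first claim follows.

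On $\{S\ge\tau\}$ we have $|\chi^A_n-\chi^B_n|\ls[w-Pw_0]_{\beta'}$. So the variable in the second claim is at most
\[
t^{-1}\big([w-Pw_0]_{\beta'}+\|w_\tau\|_\beta+E_n\big).
\]
It vanishes on an overwhelming event, and the second claim follows.

Now let $w_0=0$. On the overwhelming event where both cutoffs equal $1$, \eqref{P1} bounds the variable in the third claim by $t^{-1/2-\g-}[w]_{\beta'}$. Everywhere it is $O(t^{-1}[w]_{\beta'})$. This is clear if $S\ge\tau$. If $S<\tau$, then one solution has reached the seminorm $2R_n$. Either both cutoffs vanish, or the other solution has seminorm at most $R_n+O(1)$, and then $[w_S]_\beta\ge1$. The first claim therefore gives the bound $t^{-5/12-\g-}E_n$, and $\frac5{12}+2\g<\frac37$.
\end{proof}

\subsection{Local averaging}
We identify a function $\bar g$ on $\R^d$ with the map $v\mapsto\bar g\circ v$.

\begin{lemma}\label{bg}
Suppose that the equation is good beyond $n$, with $n+2\le N$. Let $F$ be an observable of level $n+2$ with $\|F\|\le t_{n+1}^{-1}$, and put $G=Q_{n+1}F$. There is a smooth function $\bar g$ with $\|D^j\bar g\|_\infty\ls t_{n+1}^{-j/4}\|G\|$ for $j\le2$, such that
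\[
\|Q_nG-Q'_n\cdots Q'_{k-1}\bar g\|\ls\omega\|G\|+t^{1/5}\|F\|+t^{10}\,,\qquad\omega=t^{-5\delta}(t_{n+1}/t)^{1/2}.
\]
Here $Q'$ denotes the operators of any equation that is good beyond $n$, and $k$ is any of its levels with $k>n$.
\end{lemma}
\begin{proof}
By translation invariance it suffices to work at $x=0$. Let $v\in\cB_n$, $a=v(0)$, $\rho=\rho_{n+1}$ and $I=[-\rho,\rho]$. Extend a function $f$ on $I$ to a function $\hat f$ on $\T$ by linear interpolation. Put $\hat G(f)=G(\hat f)(0)$ if $\hat f\in\cB_{n+1}$, and $\hat G(f)=0$ otherwise. This functional is bounded by $\|G\|$ and invariant under reflection.

By \eqref{smooth} at level $n+1$, for $f,f'\in\cB_{n+1}$,
\begin{equation}\label{lipG}
|G(f)(0)-G(f')(0)|\ls t^{-1/4-}\|F\|\,\|f-f'\|_{n+1,0}+t^K\|f-f'\|_\beta\,.
\end{equation}
Together with Lemma \ref{sol}, this gives
\[
Q_nG(v)(0)=\E\,\hat G(V_\tau|_I)+O(t^{1/5}\|F\|+t^{10})\,.
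\]

A function $f$ on $I$ is determined by its derivative and by $\bar f=\frac12(f(-\rho)+f(\rho))$. Each component of $\Phi_\tau$ has the covariance function $\mathcal C=\int_0^\tau P_{2r}\,dr$, and $\mathcal C''=\frac12(P_{2\tau}-\delta_0)$. This has three consequences.
\begin{itemize}
\item On $I$, the covariance of $\partial_x\Phi_\tau$ differs from $\frac12\mathrm{Id}$ by an operator of Hilbert--Schmidt norm $O(\rho/\sqrt t)$.
\item For $y\in I$, the covariance of $\bar\Phi_\tau$ with $\partial_x\Phi_\tau(y)$ is $\frac12(\mathcal C'(y-\rho)+\mathcal C'(y+\rho))$. This is $O(\rho/\sqrt t)$, because the contributions of the jump of $\mathcal C'$ at $0$ cancel.
\item The variance of $\bar\Phi_\tau$ is of order $\sqrt t$.
\end{itemize}
The total variation distance between two centred Gaussian measures is bounded by a multiple of the Hilbert--Schmidt norm of their relative covariance minus the identity. So, at a cost $O(\omega)$ in total variation, we may replace $\Phi_\tau|_I$ by $\bar\Phi_\tau+\mathsf B$. Here $\mathsf B$ is an independent Brownian path on $I$, with variance $\frac12$ per unit length and $\bar{\mathsf B}=0$.

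Let $\mu=\partial_xP_\tau v(0)$. Then $\rho|\mu|^2\ls\omega$, and $\partial_xP_\tau v=\mu+O(\rho\,t^{-3/4-2\delta})$ on $I$. By ellipticity and the Cameron--Martin formula,
\[
\E\,\hat G(V_\tau|_I)=\E\,\hat G\big(y\mapsto\bar V_\tau+\mu y+\sigma(a)\mathsf B(y)\big)+O(\omega\|G\|)\,.
\]
By reflection invariance, the expectation on the right is even in $\mu$. The average of the Cameron--Martin densities for $\mu$ and $-\mu$ is $e^{-\theta^2/2}\cosh(\theta\mathsf Z)$, where $\mathsf Z$ is standard normal and $\theta^2\ls\omega$. This average is $1+O(\theta^2)$ in $L^1$. We may therefore set $\mu=0$, at a cost $O(\omega\|G\|)$.

By \eqref{lipG} we may also replace $\sigma(a)$ by $\sigma(\bar V_\tau)$, at a cost $O(t^{1/5}\|F\|+t^{10})$. Thus, up to the allowed error,
\[
Q_nG(v)(0)=\E\,g_0(\bar V_\tau)\,,\qquad\text{where}\quad g_0(z)=\E\,\hat G\big(z+\sigma(z)\mathsf B\big)\,.
\]
The function $g_0$ does not depend on $v$ and is bounded by $\|G\|$. Let $\bar g$ be its convolution with the centred Gaussian density of covariance $t_{n+1}^{1/2}\,\mathrm{Id}$. It satisfies the stated derivative bounds.

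Finally, let $r\in[\tau,t]$ be the total time run by $Q'_n\cdots Q'_{k-1}$. The probability that one of their cutoffs differs from $1$ is negligible. So Lemma \ref{sol} gives
\[
Q'_n\cdots Q'_{k-1}\bar g(v)(0)=\E\,\bar g(V_r(0))+O(t^{1/5}\|G\|)\,.
\]
Both $\E\,\bar g(V_r(0))$ and $\E\,g_0(\bar V_\tau)$ are integrals of $g_0$ against Gaussian laws on $\R^d$. The covariances of these laws are comparable to $\sqrt t\,\mathrm{Id}$ and differ by $O(\rho)$. Their means differ by $O(\rho^2t^{-3/4-2\delta})$. Their total variation distance is therefore $O(\omega)$.
\end{proof}

\subsection{Choice of the counterterm}
Near the scale of the mollifier, every admissible $g$ is acceptable.

\begin{lemma}\label{fine}
Consider any equation, and let $k\le N$ satisfy $t_k\le t_N^{1-102\g}$. For $v\in\cB_k$ and $a=v(x)$,
\[
b_k(v)(x)=\ell^\eps_{s_k}(v)(x)-\E\,g(V_{s_k}(x))+O(t_N^{-1/2+150\g})\,.
\]
In particular $\|b_k-\ell^\eps_{s_k}\|\ls t_k^{-1/2+49\g}$, and the equation is good at level $k$.
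\end{lemma}
\begin{proof}
The second assertion follows from the first and \eqref{adm}. For $k=N$, the first follows from $\|\Gamma_\eps-\Gamma\|_\infty\ls t_N^{\alpha/4}$.

Let $k<N$. By downward induction the equation is good beyond $k$. Now $b_k(v)$ is the mean of $b(u_{t_k})$ times a product of cutoffs, and this product equals $1$ outside an event of negligible probability. By Lemma \ref{sol}, on an overwhelming event,
\[
b(u_{t_k})(x)=\Gamma(a)\Lambda^{\eps,a}_0(V_{t_k})(x)-g(V_{t_k}(x))+O\big(t_N^{-1/2-}t_k^{\alpha/4}+t_N^{-3/4-}t_k^{1/2-2\g}\big).
\]
The error is $O(t_N^{-1/2+150\g})$. We conclude by \eqref{gauss}.
\end{proof}

Let $m_0$ be the least integer with $(1+\eta)^{-m_0}\le1-100\g$. We call an equation with $N>m_0$ \emph{renormalised} if
\begin{equation}\label{ren}
\|b_k-\ell^0_{t_k}\|\le t_k^{-1/2}\sum_{j=k}^{N-m_0}t_j^{40\g}\qquad\text{for }0\le k\le N-m_0\,.
\end{equation}
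By \eqref{ellb} and Lemma \ref{fine}, a renormalised equation is good at every level, with room to spare. The same two facts show that an equation with $N=m_0+1$ and $g=0$ is renormalised.

\begin{proposition}\label{match}
Let $A$ be a renormalised equation with finest level $N$, and put $m=N-m_0$. Let $t_{N+2}<\eps^2\le t_{N+1}$. There is an admissible $g$ such that the equation $B$ defined by $\eps$ and $g$ is renormalised, and
\[
E_n\ls t_N^{90\g}\qquad\text{for all }n<m\,.
\]
\end{proposition}
\begin{proof}
Write $\vt=t_N$, so that $\vt^{1-100\g}\le t_m\le\vt^{1-100\g-}$ and $\kappa\le\vt^{100\g}$. We modify $B$ finitely many times. As long as its function $g$ is admissible, $B$ is good at the levels $k\ge m-1$, by Lemma \ref{fine}. It is also good at every level $k\le m$ where $t_k^{1/2}\|\Delta_k\|\ls\vt^{90\g}$, because $A$ is renormalised.

\emph{Step 1: the initial choice.} We first give $B$ the function $g$ of $A$. It satisfies \eqref{adm} at level $N+1$ with an extra factor $\frac12$. In Lemma \ref{fine} the terms containing $g$ are then the same for $A$ and $B$. Together with \eqref{ellb}, this gives
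\[
t_k^{1/2}\|\Delta_k\|\ls\vt^{100\g-}\qquad\text{for }k=m-1,\,m\,.
\]

\emph{Step 2: gaining one level.} Let $0\le n\le m-2$ with $t_n\le\vt^{10\g}$, and suppose that
\[
\mathsf D:=\vt^{100\g}+\max_{n<k\le m}t_k^{1/2}\|\Delta_k\|\le\vt^{99\g}.
\]
The number of levels between $n$ and $m$ is bounded, so $E_{n+1}\le E_n\ls\vt^{-\eta}\mathsf D$. Put $F=\Delta_{n+2}$ and $G=Q^A_{n+1}F$. Since $t_n^{1/14-}\vt^{-\eta}\le1$, two applications of \eqref{rec} give
\[
\|G\|\ls t_{n+1}^{-1/2}\mathsf D\,,\qquad\|\Delta_n-Q^A_nG\|\ls t_n^{-1/2}\mathsf D\,.
\]
Let $\bar g$ be the function given by Lemma \ref{bg}. Then
\begin{equation}\label{killed}
\|\Delta_n-Q^B_n\cdots Q^B_N\bar g\|\ls t_n^{-1/2-5\delta}\,\mathsf D\,.
\end{equation}

Let $B'$ be obtained from $B$ by adding $\bar g$ to $g$. We have
\[
\|D^j\bar g\|_\infty\ls t_m^{-1/2-j/4}\vt^{99\g}\le\vt^{-1/2+149\g-j/4}.
\]
So admissibility survives a bounded number of such additions.

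Put $\Delta'_k=b^{B'}_k-b^B_k$, so that $\Delta'_{N+1}=-\bar g$. We compare $B$ with $B'$ by Lemma \ref{comp}, in the case $\kappa=0$. Let $n\le k\le N$, and suppose that $\|\Delta'_j\|\le2\|\bar g\|_\infty$ for all $j>k$. Then $B'$ is good beyond $k$, and \eqref{rec} gives
\[
\|\Delta'_k-Q^B_k\Delta'_{k+1}\|\ls t_k^{1/14}\|\bar g\|_\infty\,.
\]
These errors have a small sum. By downward induction we get $\|\Delta'_k\|\le2\|\bar g\|_\infty$ for all $k\ge n$, and
\[
\|\Delta'_n+Q^B_n\cdots Q^B_N\bar g\|\ls t_n^{1/14}\|\bar g\|_\infty\ls t_n^{-1/2}\mathsf D\,.
\]
We add this to \eqref{killed} and replace $B$ by $B'$. The new value of $\mathsf D$, with the level $n$ now included in the maximum, is at most $t_n^{-6\delta}\mathsf D$.

We have $\prod_{n<m}t_n^{-6\delta}\le\vt^{-6\delta/\eta}=\vt^{-6\eta}$. So the condition $\mathsf D\le\vt^{99\g}$ persists. We repeat Step 2 until we reach the smallest $n_*\ge0$ with $t_{n_*}\le\vt^{10\g}$. This fixes $g$.

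\emph{Step 3: the coarse levels.} If $n_*>0$, then $t_{n_*}\ge\vt^{11\g}$, and hence $\|\Delta_{n_*}\|\le\vt^{90\g}$. For $n\le n_*$ put
\[
\mathsf D_n=\vt^{90\g}+\max_{n\le k\le n_*}\|\Delta_k\|\,.
\]
For $n<n_*$ we have $E_n\ls\vt^{98\g}+t_n^{1/2}\mathsf D_{n+1}\ls t_n^{1/2}\mathsf D_{n+1}$. As long as $B$ is good beyond $n$, \eqref{rec} gives $\mathsf D_n\le(1+Ct_n^{1/14})\mathsf D_{n+1}$. By downward induction, $\mathsf D_n\ls\vt^{90\g}$ for all $n\le n_*$.

We have shown that $E_n\ls\vt^{90\g}$ for all $n<m$, and that $t_k^{1/2}\|\Delta_k\|\le t_{m+1}^{40\g}$ for all $k\le m$. So $B$ satisfies \eqref{ren} for $k\le m$. For $k=m+1$, \eqref{ren} follows from Lemma \ref{fine} and \eqref{ellb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a reference mollifier. Proposition \ref{match} gives recursively a sequence of renormalised equations $A_N$ with $\eps^2=t_N$, for $N>m_0$. Let $u^N$ be their solutions.

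For an arbitrary mollifier $\varrho$ and $t_{N+2}<\eps^2\le t_{N+1}$, we define $c_\eps$ by applying the proposition to $A_N$. Constants depending on $\varrho$ occur only at the levels covered by Lemma \ref{fine}, where they are absorbed once $\eps$ is small. The stated bound on $c_\eps$ follows from \eqref{adm}.

Fix $q,R,T$, and choose $n$ with $R_n>R$ and $q_{n+1}\ge q$. Let $N$ be large, and let $\tilde u$ denote $u^{N+1}$ or $u_\eps$. Let $T_R$ be the first time at which $[u^N]_\beta$ or $[\tilde u]_\beta$ is at least $R$. We apply the first claim of Lemma \ref{comp} on $\lceil T/t_n\rceil$ consecutive intervals, using the Markov property. This gives
\begin{equation}\label{cauchy}
\Big\|\sup_{r\le T\wedge T_R}\|u^N_r-\tilde u_r\|_\beta\Big\|_q\le C_{q,R,T}\big(\|u_0^N-\tilde u_0\|_\beta+t_N^{90\g}\big).
\end{equation}

Start all solutions from $v$. By the Borel--Cantelli lemma the following holds almost surely, for all integers $R,T$ and all large $N$: up to time $T\wedge T_R$, the fields $u^N$ and $u^{N+1}$ are within $2^{-N}$ of each other in $C^\beta$. So if $[u^N_r]_\beta\le R-1$ on an interval $[0,T']\subset[0,T]$ for one such $N$, then all later fields stay within $2^{1-N}$ of $u^N$ on $[0,T']$, and they converge uniformly there.

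Let $T_*$ be the supremum of the times $T'$ for which $\liminf_N\sup_{r\le T'}[u^N_r]_\beta<\infty$. The limit $u$ exists on $[0,T_*)$. Suppose that $T_*=0$, or that $T_*<\infty$ and $[u_r]_\beta$ is bounded on $[0,T_*)$. By the previous paragraph there is $R$ such that $[u^N_r]_\beta\le R-2$ on $[0,T_*]$ for all large $N$. By continuity, for one such $N$ the seminorm stays below $R-1$ slightly longer. This contradicts the definition of $T_*$. Hence $T_*>0$ and the blow-up criterion holds.

The convergence of $u_\eps$ to the same limit follows from \eqref{cauchy}. The Lipschitz bound follows from \eqref{cauchy} with two different initial conditions, and Fatou's lemma.
\end{proof}

\section{It\^o formula}\label{s5}
We compare a discrete form of $(\partial_t-\partial_{xx})\varphi(u)$ with the quadratic term. Their leading parts cancel by \eqref{gauss}, and Lemma \ref{bg} turns the remainder into a function of $u$.

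In this section $\eps$ is the parameter of Theorem \ref{ito}, and $\vt=\eps^2$ is small. We replace $H$ by its mollification at scale $\eps^{3/\alpha}$. This changes the quadratic term by $O(\eps)$ on bounded subsets of $C^\beta$. Let $k$ and $i$ be the least indices with
\[
t_k\le\vt^{1-2\g},\qquad t_i\le\vt^{1+20\g}.
\]
Until the last step, $u$ is the solution of $A_N$ with $N\ge i+m_0$, and all bounds are uniform in $N$. Define
\begin{align*}
U_r&=\frac1\vt\Big[\varphi(u_{r+\vt})-P_\vt\varphi(u_r)-\int_r^{r+\vt}P_{r+\vt-s}\big((D\varphi\,\sigma)(u_s)\,dW_s\big)\Big],\\
Y_r&=U_r-H(u_r)\big[(\varrho_\eps*\partial_xu_r)^{\otimes2}-C_\eps\sigma\sigma^\top(u_r)\big].
\end{align*}

\begin{lemma}\label{taylor}
Put $r_0=\tau_k-\vt$, and $F(v)=\E[\chi_kY_{r_0}]$ for $v\in\cB_k$. Then $F$ is an observable of level $k$, and
\[
\|F\|\ls\vt^{-1/2+3\g-},\qquad\|\langle\chi_kY_{r_0}-F(v),\psi\rangle\|_2\ls\vt^{-1/2+3\g}\|\psi\|_{L^2}\,.
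\]
Moreover $\1_{S_k\ge\tau_k}(1-\chi_k)Y_{r_0}(x)$ is negligible in $L^2$.
\end{lemma}
\begin{proof}
The bound on $DF$ follows from Lemma \ref{lin}, since $\|DH\|_\infty\ls\eps^{-3/\alpha}$ and $1/\g=1000/\alpha$. The last assertion follows from Lemma \ref{sol}.

Fix $x$, let $a=v(x)$, and work at level $k$ on the event $\{S\ge\tau\}$. We make four replacements in $Y_{r_0}(x)$, and measure their cost in $L^2$ by Lemma \ref{sol}.
\begin{enumerate}
\item In $U$, replace $\varphi$ by its Taylor polynomial of degree two at $a$. This costs $\vt^{-1}t_k^{1/2+\alpha/4-}$. The linear part of the polynomial contributes exactly $D\varphi(a)\,\vt^{-1}\int_{r_0}^\tau P_{\tau-s}b(u_s)\,ds$.
\item In the contribution of the quadratic part, replace $u$ by $V$ and $\sigma(u)$ by $\sigma(a)$. This costs $\vt^{-1}t_k^{3/4-2\g-}$.
\item In the linear part, replace $b(u_s)$ by $b_i(u_{s-t_i})$, and then by $\ell^0_{t_i}(u_{s-t_i})$. The test function has $\|\cdot\|_*\ls\vt^{-3/4}$. By the first claim of Lemma \ref{sol} and by \eqref{ren}, this costs $\vt^{-3/4}t_i^{1/4-\g-}+t_i^{-1/2+40\g}$.
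\item In $\ell^0_{t_i}$ and in the term containing $H$, freeze the coefficients at $a$ and replace $u$ by $V$. This costs $t_i^{-1/2-}t_k^{\alpha/4}+t_i^{-3/4-}t_k^{1/2-2\g}$.
\end{enumerate}
Each cost is $O(\vt^{-1/2+3\g})$. The result $Y^0(x)$ is a polynomial of degree two in the noise, and its $L^2$ norm is $O(t_i^{-1/2-})$. Resampling the noise outside $I_k(x)$ changes it by a negligible amount. Lemma \ref{mart} gives the second bound.

To compute the mean, note that
\[
(\partial_s-\partial_{xx})\,\E(V_s-a)^{\otimes2}=-2(\partial_xP_sv)^{\otimes2}+\|P_s\|_{L^2}^2\,\sigma\sigma^\top(a)=-2\Lambda_s^{0,a}(v)\,.
\]
Together with \eqref{gauss}, this gives
\[
\E\,Y^0(x)=H(a)\Big[\frac1\vt\int_{r_0}^\tau P_{\tau-s}\Lambda^{0,a}_s(v)\,ds-\Lambda^{\eps,a}_{r_0}(v)\Big](x)+O(\eps)\,.
\]
The bracket is $O(\vt\,t_k^{-3/2-})=O(\vt^{-1/2+3\g-})$, which proves the first bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ito}]
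Let $n_*$ be the least index with $t_{n_*}\le\vt^\g$. Put $F_k=F$ and $g_k=0$, and define
\[
F_n=Q_n(F_{n+1}-g_{n+1})\,,\qquad n_*\le n<k\,.
\]
For $n\le k-2$, $g_{n+1}$ is the function that Lemma \ref{bg} associates with $F_{n+1}=Q_{n+1}(F_{n+2}-g_{n+2})$. That lemma gives
\[
t_n^{1/2}\|F_n\|\ls t_n^{-5\delta}\max_{j>n}t_j^{1/2}\|F_j\|+t_n^{10}\,.
\]
As in Proposition \ref{match}, the product of the losses is $\vt^{0-}$. Hence
\begin{equation}\label{Fn}
\|F_n\|+\|g_n\|_\infty\ls t_n^{-1/2}\vt^{2\g-}\quad(n_*<n\le k)\,,\qquad\|F_{n_*}\|\ls\vt^{\g}\,.
\end{equation}

Fix $\psi$ and $R$. For two fields, write $Y\approx Y'$ if $\langle Y-Y',\psi\rangle\to0$ in probability as $\eps\to0$, on the event $\{\sup_{r\le T}[u_r]_\beta\le R\}$ and uniformly in $N$. For small $\eps$ we have $R<R_{n_*}$. We claim that
\[
Y_r\approx F(u_{r-r_0})\approx F(u_r)\,,\qquad(F_{n+1}-g_{n+1})(u_r)\approx F_n(u_{r-\tau_n})\approx F_n(u_r)\,.
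\]
In each chain the first difference is a centred term plus a negligible cutoff error. By Lemmas \ref{mart} and \ref{taylor} and by \eqref{Fn}, the centred terms contribute $O(\vt^{2\g-})$ in $L^2$. The second difference amounts to a time shift of $\psi$, and costs $O(t_k\|F\|)$ or $O(t_n\|F_n\|)$. This proves the claim.

The number of levels is bounded, so
\[
Y\approx g^N_\eps(u)\,,\qquad\text{where}\quad g^N_\eps=\sum_{n_*<n\le k}g_n=O(\vt^{-1/2+3\g-})\,.
\]
For fixed $\eps$, the functions $g^N_\eps$ are bounded and Lipschitz uniformly in $N$. Along a subsequence they converge locally uniformly to a function $g_\eps$. By Theorem \ref{main}, the relation $Y\approx g_\eps(u)$ passes to the limit field $u$. Since $R$ is arbitrary, it holds on $\{T<T_*\}$. We set $c^\varphi_\eps=C_\eps H\sigma\sigma^\top-g_\eps$.

Finally we move the difference quotient and the heat kernels in $\langle U,\psi\rangle$ onto $\psi$. By the stochastic Fubini theorem and the It\^o isometry,
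\[
\langle U,\psi\rangle\longrightarrow\big\langle(\partial_t-\partial_{xx})\varphi(u),\psi\big\rangle-\int_0^T\!\!\int_\T\psi\,(D\varphi\,\sigma)(u)\,dW
\]
in probability on $\{T<T_*\}$. This proves the formula.
\end{proof}

\end{document}
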